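\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pr}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\begin{center}
{\LARGE\bf Localization at All Energies\\[2mm] in a Disordered Waveguide}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider two random operators with Dirichlet conditions in an infinite tube of bounded cross-section $\omega$. One is the continuum Anderson Hamiltonian in $\omega\times\R$. The other is the Laplacian in a tube made of twisted pieces of random lengths and angles, where $\omega$ is not rotationally invariant. The disorder may be arbitrarily weak, and we suppose that the unperturbed piece is a non-isolated point of the support of its law. We show that the Green function decays exponentially at almost every energy. If the coupling constants, respectively the lengths, have a density of bounded variation, then almost surely the whole spectrum is pure point, with exponentially decaying eigenfunctions.
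\end{abstract}

\section{Introduction}

The subject of this paper is a quantum particle in an infinite tube with bounded cross-section $\omega$. The tube either carries a random potential or is twisted at random about its axis.

On the line, disorder of any strength localizes all states, see \cite{GMP,DSS}. The same holds on a lattice strip \cite{KLS}, and there are results for finite systems of coupled equations on the line \cite{BS,B1}. These proofs rest on products of random matrices of finite size. A waveguide has infinitely many transverse modes, and the Cauchy problem along its axis is ill-posed, so such matrices are not available. Localization at all energies for the continuum Anderson model on a strip has remained an open problem, see the survey \cite{B2}.

Results on random waveguides have centred on the bottom of the spectrum. Localization there was proved for a randomly varying boundary in \cite{KS}; see also \cite{BV} for weak disorder, and the recent paper \cite{RR} for random boundary conditions. For randomly twisted tubes, Lifshits tails were found in \cite{KKR}. We know of no proof of localization for such tubes at any energy.

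Here we prove localization in the entire spectrum, both for the Anderson model in a tube of any dimension and for a tube of random pitch. The hypotheses are given with our main result, Theorem \ref{main}.

One step of our proof is analogous to the method of Briet, Kova\v r\'{\i}k, Raikov and Soccorsi \cite{BKRS}, who count the bound states of a twisted tube. They project on the one transverse mode which matters at the bottom of the spectrum and obtain a one-dimensional problem. In that problem the twisting acts through the angular derivative of the mode, which vanishes only for a disk. We carry out a related reduction at an arbitrary energy. Across a long straight part of the tube only the finitely many propagating modes survive. The angular derivatives of these modes force a twisted piece to reflect each of them, see Proposition \ref{ang} and Lemma \ref{back}. Then we assemble weak reflectors into an almost perfect mirror, see Theorem \ref{mirror}. Mirrors are very rare, but we show that their mere occurrence makes the Green function decay exponentially. Finally, we pass to pure point spectrum by spectral averaging.

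Several tools are borrowed. The use of long free stretches to vary phases goes back to \cite{P}, that of the Zariski closure to \cite{GM}, and that of fractional moments to \cite{AM,AENSS}. The last step follows the scheme of \cite{Ko,SW}. It averages along a direction which moves all the random variables at once, as in \cite{Kl}, with a nonlinear dependence on the parameter, as in \cite{CHM}.

\section{The Waveguide Hamiltonian}

\subsection{The general case}

Let $\omega\subset\R^{d-1}$, $d\ge2$, be bounded, open and connected, and let $L$ be the Dirichlet Laplacian in $\h=L^2(\omega)$. Its distinct eigenvalues $E_1<E_2<\dots$ are called \emph{thresholds}. The corresponding eigenspaces and projections are $\h_j$ and $P_j$. A \emph{configuration} is a sequence $\xi=(\xi_n)_{n\in\mathbb Z}$ of \emph{cells}. It defines an operator $H=H(\xi)$ in one of two ways.

\medskip\noindent\textbf{Model I.} Fix bounded functions $v_1,\dots,v_q\ge0$ on $\omega\times(0,1)$ whose sum $v$ is positive on some nonempty open set. A cell is a vector $\xi_n=(\lambda_{n,1},\dots,\lambda_{n,q})\in\R^q$, and its length is $\ell_n=1$. We set $H=-\Delta+V$ in $\omega\times\R$ with Dirichlet conditions, where
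$$V(x_t,x)=\sum_{i=1}^q\lambda_{n,i}\,v_i(x_t,x-n),\qquad n<x<n+1 .$$

\noindent\textbf{Model II.} Let $d=3$. Suppose that $\partial\omega$ is Lipschitz and piecewise $C^2$, and that $\omega$ is not invariant under all rotations about the origin. Fix a real $w\in L^\infty(0,1)$, $w\neq0$. A cell is a pair $\xi_n=(\ell_n,\tau_n)\in(0,\infty)\times\R$. Put $x_0=0$, $x_{n+1}=x_n+\ell_n$, and define a Lipschitz function $\theta$ by
$$\theta(0)=0,\qquad \dot\theta(x)=\frac{\tau_n}{\ell_n}\,w\Big(\frac{x-x_n}{\ell_n}\Big),\quad x_n<x<x_{n+1}.$$
Then $H$ is the Dirichlet Laplacian in $\{(O_{\theta(x)}x_t,x):x_t\in\omega,\ x\in\R\}$, where $O_\theta$ is the clockwise rotation by $\theta$. For $w=1$ the tube consists of helical pieces with lengths $\ell_n$ and angles $\tau_n$.

\medskip
A cell is \emph{straight} if all its $\lambda$'s vanish, respectively if $\tau=0$. All cells range over a fixed compact set $\Xi$, on which the constants may depend.

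Undo the rotation, and map the $n$th cell affinely onto the interval $(n,n+1)$ of a variable $y$. Then $H$ acts in $L^2(\R,\ell\,dy;\h)$ and has the form domain $\W=H^1_0(\omega\times\R)$. The form of $H-z$ is $Q(z)=Q_\R(z)$, where
$$Q_J(z)[u,\psi]=\int_J\Big(\ell^{-1}\langle\D u,\D\psi\rangle+\ell\langle L^{1/2}u,L^{1/2}\psi\rangle+\ell\langle(V-z)u,\psi\rangle\Big)dy .$$
Here $\ell=\ell_n$ on $(n,n+1)$. In Model I, $\D=\partial_y$. In Model II, $V=0$ and $\D=\partial_y+\tau_nw(y-n)\partial_\varphi$, with $\partial_\varphi$ the angular derivative in $\R^2$. We write $Q_J(z)[u]=Q_J(z)[u,u]$, and we regard $Q_J(z)$ as a map from $\W_J$, the space of restrictions to $J$, into its antidual. Since $\|\partial_\varphi f\|\le C\|L^{1/2}f\|$, for bounded $z$ we have
\begin{equation}\label{gard}
\re Q_J(z)[u]\ge c\|u\|_{\W_J}^2-C\int_J\|u\|^2dy .
\end{equation}

The traces $\gamma_nu=L^{1/4}u(n)$ are bounded from $\W$ onto $\h$. For non-real $z$ and $f\in\h$, let $\K_n^\pm f$ be the unique solution of finite energy on the half-line $J^\pm=\{\pm(y-n)>0\}$ with trace $f$ at $n$. Define bounded operators in $\h$ by
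$$G(m,n)=\gamma_mQ(z)^{-1}\gamma_n^*,\qquad T(m,n)=\gamma_m\K_n^\pm\quad(\pm(m-n)\ge0),$$
$$\langle M_n^\pm f,\gamma_n\psi\rangle=Q_{J^\pm}(z)[\K_n^\pm f,\psi].$$
The operators $\K_n^\pm$, $M_n^\pm$ and $T(m,n)$ depend only on the cells in the relevant half-line. If $\im z>0$, then $\im M_n^\pm\le0$. Uniqueness of the solutions gives
\begin{equation}\label{coc}
\begin{gathered}
G(m,n)=T(m,n)G(n,n),\qquad G(n,n)=(M_n^-+M_n^+)^{-1},\\
T(k,n)=T(k,m)T(m,n)\quad\text{for $m$ between $n$ and $k$.}
\end{gathered}
\end{equation}
Moreover $G(m,n;z)^*=G(n,m;\bar z)$. The coefficients are real, so replacing $z$ by $\bar z$ changes no norm. Hence
\begin{equation}\label{fact}
\|G(n,0)\|\le\|T(n,m')\|\,\|G(m',m)\|\,\|T(0,m)\|,\qquad 0\le m\le m'\le n .
\end{equation}

\subsection{The straight tube and its channels}\label{chan}

For $\im z>0$ let $p(z)=(z-L)^{1/2}$, with $\im p(z)>0$. On a straight half-line $M_n^\pm$ equals $M(z)=-ip(z)L^{-1/2}$. This function continues analytically through every real $E$ which is not a threshold. Fix such an $E$, and put
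$$p=p(E),\quad M=M(E),\quad\Lambda=L^{1/4}|p|^{-1/2},\quad P=\sum_{E_j<E}P_j,\quad N=\operatorname{rank}P .$$
The operators $M$ and $\Lambda$ are bounded and boundedly invertible. Vectors in $P\h$ are called \emph{open}.

A \emph{word} is a finite sequence of cells, occupying an interval $(m,n)$. A solution on $(m,n)$ is a function $u\in\W_{(m,n)}$ for which there are $\nu_m,\nu_n\in\h$ with
$$Q_{(m,n)}(E)[u,\psi]=\langle\nu_n,\gamma_n\psi\rangle-\langle\nu_m,\gamma_m\psi\rangle,\qquad\psi\in\W_{(m,n)} .$$
At either end we define the \emph{amplitudes} $a,b\in\h$ by
$$\gamma u=\Lambda(a+b),\qquad \nu=-M\Lambda(a-b).$$
They are continuous at a junction across which $u$ solves the equation. We call the word \emph{regular} if
$$\mathcal A=Q_{(m,n)}(E)+\gamma_m^*M\gamma_m+\gamma_n^*M\gamma_n$$
is invertible. By \eqref{gard} and $\re M\ge0$, this operator is Fredholm of index zero. A function $u$ is a solution with incoming amplitudes $a_m,b_n$ if and only if $\mathcal Au=2\gamma_m^*M\Lambda a_m+2\gamma_n^*M\Lambda b_n$. So a regular word has a bounded \emph{scattering operator}
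$$\begin{pmatrix}b_m\\a_n\end{pmatrix}=\mathsf S\begin{pmatrix}a_m\\b_n\end{pmatrix},\qquad
\mathsf S=\begin{pmatrix}\mathsf r&\mathsf t'\\\mathsf t&\mathsf r'\end{pmatrix}.$$
Regularity persists, and $\mathsf S$ varies continuously in norm, if we perturb the cells or replace $Q(E)$ by $Q(z)$ with $z$ near $E$, keeping $M$ and $\Lambda$ fixed. A straight word of total length $l$ is regular, with $\mathsf r=\mathsf r'=0$ and $\mathsf t=\mathsf t'=e^{ilp}$.

At real energy the flux $\im\langle\nu,\gamma u\rangle$ is the same at both ends. If $a$ or $b$ is open, then
\begin{equation}\label{flux}
\im\langle\nu,\gamma u\rangle=\|Pa\|^2-\|Pb\|^2 .
\end{equation}
Therefore the compression $S$ of $\mathsf S$ to the open vectors is a unitary $2N\times2N$ matrix. We denote its blocks by $r,t',t,r'$.

The geometric hypothesis of Model II enters only through the following analogue of \cite[Proposition 2.2]{BKRS}, the criterion for a disk.

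\begin{pr}\label{ang}
In Model II, let $0\ne\phi\in\h_j$. Then $\partial_\varphi\phi\notin H^1_0(\omega)$, that is, $\sum_kE_k\|P_k\partial_\varphi\phi\|^2=\infty$.
\end{pr}

\begin{proof}
Since $\omega$ is not rotationally invariant, $\partial\omega$ contains a $C^2$ arc on which the rotation field is nowhere tangent. The function $\phi$ is $C^1$ up to this arc, and there $\partial_\varphi\phi$ is a non-vanishing multiple of its normal derivative. If $\partial_\varphi\phi\in H^1_0(\omega)$, then both Cauchy data of $\phi$ vanish on the arc. The extension of $\phi$ by zero then solves the Helmholtz equation across the arc, so it is real analytic there. As $\omega$ is connected, $\phi=0$.
\end{proof}

\section{Existence of Almost Perfect Mirrors}\label{secm}

By a \emph{test cell} we mean a cell with $\lambda_1=\dots=\lambda_q\ne0$ in Model I, and a cell with $\tau\neq0$ in Model II.

Let $E>E_1$. A unitary matrix $S$ with invertible $t$ has $\|r\|<1$. It defines a transfer matrix $\mathcal T\in U(N,N)$ by $(a_m,b_m)=\mathcal T(a_n,b_n)$, with blocks $\mathcal T_{11}=t^{-1}$ and $\mathcal T_{21}=rt^{-1}$. Every element of $U(N,N)$ arises in this way. Write $S_1*S_2$ for the scattering matrix corresponding to $\mathcal T_1\mathcal T_2$. Its upper left block is
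\begin{equation}\label{star}
r_1+t_1'r_2(1-r_1'r_2)^{-1}t_1 .
\end{equation}
A \emph{phase} is an operator $U=\sum_{E_j<E}u_jP_j$ with $|u_j|=1$. Let $S_U$ be the scattering matrix with $r=r'=0$ and $t=t'=U$. Its transfer matrix is $\operatorname{diag}(U^{-1},U)$. We denote by $\mathcal S(S)$ the $*$-semigroup generated by $S$ and all the $S_U$.

\begin{theorem}\label{mirror}
Consider a sequence of test cells converging to a straight cell. For all but countably many $E>E_1$, one of these cells is regular, its matrix $S$ has invertible $t$, and $\mathcal S(S)$ contains matrices whose block $t$ has arbitrarily small norm.
\end{theorem}

The proof requires two lemmas.

\begin{lemma}\label{back}
Fix a test cell and an index $j$. The set of energies $E>E_j$ at which the cell is regular and $P_jrP_j$ is not invertible in $\h_j$ is at most countable.
\end{lemma}

\begin{proof}
Put the test cell at $(0,1)$, let all the other cells be straight, and consider in $\h_j$ the matrix
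$$F(z)=P_j\big(G(0,0;z)-(2M(z))^{-1}\big)P_j .$$
It is analytic in the upper half-plane and near large negative $z$. We have $G(0,0;z)=\gamma_0\mathcal A(z)^{-1}\gamma_0^*$, where $\mathcal A(z)$ is $\mathcal A$ with $Q(z)$ and $M(z)$ in place of $Q(E)$ and $M$. So $F$ continues analytically through each regular energy, and there
$$G(0,0)=\Lambda(1+\mathsf r)\Lambda^{-1}(2M)^{-1},\qquad F(E)=P_jrP_j(2M)^{-1}.$$
It therefore suffices to show that $F(z)$ is definite at $z=E_j-\kappa^2$ for some large $\kappa>0$. For $f\in\h_j$ we have
\begin{equation}\label{var}
E_j^{-1/2}\langle F(z)f,f\rangle=\max_{u\in\W}\big(2\re\langle u(0),f\rangle-Q(z)[u]\big)-\frac{\|f\|^2}{2\kappa}.
\end{equation}

In Model I let $R_0$ be the resolvent of the straight tube, and set $u_0=(2\kappa)^{-1}e^{-\kappa|y|}f$. By the resolvent identity, \eqref{var} equals
$$-\lambda\big\langle(1+\lambda v^{1/2}R_0v^{1/2})^{-1}v^{1/2}u_0,\,v^{1/2}u_0\big\rangle .$$
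For large $\kappa$ the inverse is a positive definite operator. If $f\ne0$, then $v^{1/2}u_0\neq0$, because $f$ is real analytic. So $F(z)$ is definite.

In Model II we claim that for large $\kappa$
\begin{equation}\label{claim}
Q(z)[u]>2\kappa\qquad\text{whenever }\|P_ju(0)\|=1 .
\end{equation}
By homogeneity, this makes \eqref{var} negative for $f\ne0$. To prove the claim, return to the twisted tube, extend $u$ by zero, and view it as a function of $x$ with values in $L^2(\R^2)$. Put $\phi=P_ju(0)$ and write $u=e^{-\kappa|x|}\phi+u_1$. Since $u_1(0)\perp\phi$,
\begin{equation}\label{long}
\int\big(\|\partial_xu\|^2+\kappa^2\|u\|^2\big)dx\ge2\kappa+\kappa^2\int\|u_1\|^2dx .
\end{equation}
For almost every $x$ we have $u(x)\circ O_{\theta(x)}\in H^1_0(\omega)$. Expand this function in the eigenfunctions of $L$, and drop the terms whose index exceeds some $k_0>j$. Using $\frac12\|X\|^2-\|Y\|^2\le\|X+Y\|^2\le2\|X\|^2+2\|Y\|^2$, we get
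\begin{equation}\label{trans}
\|\nabla_tu\|^2-E_j\|u\|^2\ge e^{-2\kappa|x|}h_\phi(\theta(x))-2E_{k_0}\|u_1\|^2,
\end{equation}
where
$$h_\phi(s)=\sum_{k\le k_0}c_k\|P_k(\phi\circ O_s|_\omega)\|^2,\qquad
c_k=\begin{cases}\frac12(E_k-E_j),&k\ge j,\\ 2(E_k-E_j),&k<j.\end{cases}$$
The extension of $\phi$ by zero lies in $H^1(\R^2)$, and $c_j=0$. Hence
$$h_\phi(s)=s^2\sum_{k\le k_0}c_k\|P_k\partial_\varphi\phi\|^2+o(s^2),\qquad s\to0,$$
uniformly on the unit sphere of $\h_j$. By Proposition \ref{ang} and the compactness of this sphere, we can fix $k_0$ so that the sum exceeds $2$ for all such $\phi$. Then $h_\phi(s)\ge s^2$ for $|s|\le s_1$, with some $s_1>0$, and $h_\phi\ge-C$ everywhere.

Let $x_*=\inf\{x:\theta(x)\ne0\}\ge0$. Choose $\delta>0$ so that $|\theta|\le s_1$ on $(-\infty,x_*+2\delta]$. For large $\kappa$,
$$\int e^{-2\kappa|x|}h_\phi(\theta(x))\,dx\ge e^{-2\kappa(x_*+\delta)}\int_{x_*}^{x_*+\delta}\theta^2dx-\frac{C}{\kappa}\,e^{-2\kappa(x_*+2\delta)}>0 .$$
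If also $\kappa^2\ge2E_{k_0}$, then \eqref{long} and \eqref{trans} give \eqref{claim}.
\end{proof}

\begin{lemma}\label{alg}
Let $S$ be unitary, and suppose that $t$ and all the blocks $P_jrP_j$, $E_j<E$, are invertible. Then the infimum of $\|t\|$ over $\mathcal S(S)$ is zero.
\end{lemma}

\begin{proof}
First we find $S_2\in\mathcal S(S)$ with $r_2$ invertible. Let $\mathcal G$ be the Zariski closure in $GL(2N,\C)$ of the transfer matrices of $\mathcal S(S)$. A closed submonoid of an algebraic group is a group. The group $\mathcal G$ contains $\operatorname{diag}(U^{-1},U)$ for all $U=\sum u_jP_j$ with $u_j\in\C\setminus\{0\}$. Orbits of algebraic groups are smooth locally closed varieties \cite[\S1.8]{Bo}. Consider the $\mathcal G$-orbit of the subspace $\{b=0\}$, and let $\mathcal O$ be the set of matrices $X$ whose graph $\{b=Xa\}$ belongs to it.

The set $\mathcal O$ contains $0$ and $r$, and it is invariant under $X\mapsto UXU$. In particular it is a complex cone which is smooth at its vertex. Such a cone lies in its tangent space at $0$ and contains a neighbourhood of $0$ in it, so it is a linear space. Taking the coefficient of $u_j^2$ in $UrU$, we find $P_jrP_j\in\mathcal O$. Thus $\mathcal O$ contains the invertible matrix $\sum_jP_jrP_j$. Consequently the polynomial $\det\mathcal T_{21}$ does not vanish identically on $\mathcal G$, nor on the Zariski dense semigroup. This gives $S_2$.

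Now let $S_1$ maximize $|\det r_1|$ over the closure of $\mathcal S(S)$ in $U(2N)$. The maximum is positive. The matrices $r_1$ and $r_1'$ have the same singular values, so both are invertible. As $\|r_2\|<1$, the rational function
$$\Delta(\zeta)=\det\big(r_1+\zeta\,t_1'r_2(1-\zeta r_1'r_2)^{-1}t_1\big)$$
is holomorphic on the closed unit disk. Insert a scalar phase in front of $S_2$. By \eqref{star} and continuity in $S_1$, we obtain $|\Delta(\zeta)|\le|\det r_1|=|\Delta(0)|$ for $|\zeta|=1$. By the maximum principle $\Delta$ is constant. Letting $\zeta\to\infty$, we get
$$\det r_1=\det\big(r_1-t_1'(r_1')^{-1}t_1\big).$$
The Schur complement on the right is the inverse of the upper left block of $S_1^{-1}=S_1^*$. So it equals $(r_1^*)^{-1}$, and $|\det r_1|=1$. Since $r_1^*r_1+t_1^*t_1=1$, we conclude that $t_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mirror}]
Discard the thresholds, and the countably many energies excluded by Lemma \ref{back} for some $j$ and some cell of the sequence. At any other energy, the cells close to the straight one are regular and have invertible $t$, by continuity. Lemma \ref{alg} applies to them.
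\end{proof}

\section{Localization for the Waveguide with Random Cells}

\subsection{The random perturbation}

From now on the cells are independent and identically distributed.

\begin{assumption}\label{A1}
In Model I, the $\lambda_{n,i}$ are i.i.d.\ and bounded, and $0$ is a non-isolated point of the support of their law. In Model II, $(\ell_n)$ and $(\tau_n)$ are two independent i.i.d.\ sequences, the variables $\log\ell_n$ and $\tau_n$ are bounded, and $0$ is a non-isolated point of the support of the law of $\tau_n$.
\end{assumption}

\begin{assumption}\label{A2}
In addition, the law of $\lambda_{n,i}$ in Model I, respectively of $\ell_n$ in Model II, has a density of bounded variation.
\end{assumption}

For example, the $\lambda_{n,i}$ may be uniform on $[0,\lambda]$ or on $[-\lambda,\lambda]$, with any $\lambda>0$. Under Assumption \ref{A1}, the support of the law of a cell contains a straight cell $\xi^\circ$, of length $\ell_\circ$ say, and test cells converging to it. Long nearly straight words occur almost surely, and they carry Weyl sequences. Thus $[E_1,\infty)\subset\sigma(H)$.

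\subsection{Main result on the spectral type of $H$}

Let $\eta_n(y)=\max(0,1-|y-n|)$, so that $\sum_n\eta_n=1$. Put $\tilde\eta_n=\eta_{n-1}+\eta_n+\eta_{n+1}$. A function $u$ which is locally in $\W$ is \emph{tempered} if $\|\eta_nu\|_\W=O(|n|)$. It is \emph{exponentially localized} if $\|\eta_nu\|_\W\le Ce^{-c|n|}$ for some $c>0$.

We call an energy $E$ \emph{good} for $\xi$ if the norm limits $\eta_mQ(E+i0)^{-1}\eta_n:\W^*\to\W$ exist, and there is $\alpha>0$ such that for every $\delta>0$
\begin{equation}\label{good}
\|\eta_mQ(E+i0)^{-1}\eta_n\|\le C_\delta\,e^{\delta(|m|+|n|)}e^{-\alpha|m-n|},\qquad m,n\in\mathbb Z .
\end{equation}

\begin{theorem}\label{main}
Consider Model I or Model II.

(i) Under Assumption \ref{A1}, Lebesgue almost every $E\in\R$ is almost surely good. Almost surely, $H$ has no absolutely continuous spectrum.

(ii) Under Assumptions \ref{A1} and \ref{A2}, almost surely the spectrum of $H$ is pure point, and every eigenfunction is exponentially localized.
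\end{theorem}

\begin{remark}
In Model II the hypothesis on $\omega$ is necessary. If $\omega$ is rotationally invariant, the tube is straight and the spectrum is absolutely continuous.
\end{remark}

\begin{remark}
Model II with $\ell_n\equiv1$ is the alloy-type twisting of \cite{KKR}, with the single-site twisting supported in one cell. For that model we prove only part (i). We also make no claim about dynamical localization, or about laws whose support does not contain a straight cell.
\end{remark}

\subsection{Auxiliary results}

The three lemmas of this subsection are deterministic.

\begin{lemma}\label{bv}
(i) For every configuration, each of the operators
$$G(m,n),\quad T(m,n),\quad M_n^\pm,\quad\eta_mQ^{-1}\eta_n,\quad\gamma_mQ^{-1}\eta_n,\quad\eta_m\K_n^\pm$$
has a norm limit $X(E)$ at $z=E+i0$ for almost every $E$. For a bounded interval $I$ we have $\int_I\|X(E)\|^{1/2}dE\le C_I$, with $C_I$ independent of $m$, $n$ and $\xi$.

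(ii) For almost every $E$ with respect to the spectral measure of $H$, the equation $Q(E)u=0$ has a nonzero tempered solution.
\end{lemma}

\begin{proof}
Let $\tilde H$ be $H$, or its Dirichlet restriction to a half-line. Let $R(z)$ be its resolvent, and $\Pi$ its spectral projection for $(-\infty,\sup I+1]$. In the original coordinates, the kernel of $e^{-\tilde H}$ is bounded by a constant times the free heat kernel. So $\tilde\eta_m\Pi$ and $\tilde\eta_m\tilde H\Pi$ have uniformly bounded Hilbert--Schmidt norms in $L^2$. Testing the equation with $\eta_m^2u$ and using \eqref{gard}, we get
$$\|\eta_mu\|_\W\le C\big(\|\tilde\eta_mu\|_{L^2}+\|\tilde\eta_m\tilde Hu\|_{L^2}\big).$$
Hence $\eta_m\Pi:L^2\to\W$ is Hilbert--Schmidt, uniformly in $m$ and $\xi$.

The operator $\eta_m(1-\Pi)R(z)\eta_n:\W^*\to\W$ is analytic and uniformly bounded near $I$. The operator $\eta_m\Pi R(z)\eta_n$ is the Cauchy transform of a measure with values in the Hilbert--Schmidt class. The total variation of this measure is at most $\|\eta_m\Pi\|_{HS}\|\eta_n\Pi\|_{HS}$. The Cauchy transform of a finite measure $\mu$ with values in a Hilbert space has boundary values in norm almost everywhere, and their norm exceeds $s$ on a set of measure at most $C\|\mu\|/s$, see \cite[Chapter II]{St}. This proves (i) for $\eta_mR(z)\eta_n$.

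Let $\mathsf e$ be a bounded right inverse of $\gamma_n$ with values supported in $[n-1,n+1]$. Then $\K_n^\pm=\mathsf e-R(z)Q_{J^\pm}(z)\mathsf e$, with the half-line resolvent. Also $\gamma_m=\gamma_m\eta_m$. So the other operators in (i) are built from finitely many $\eta_kR(z)\eta_l$, which enter linearly with uniformly bounded coefficients.

Finally, $(1+|y|)^{-1}\Pi:L^2\to\W$ is Hilbert--Schmidt. The theorem on expansions in generalized eigenfunctions \cite{PSW} then gives, for spectrally almost every $E$, a nonzero solution with $(1+|y|)^{-1}u\in\W$.
\end{proof}

\begin{lemma}\label{dec}
Let $E$ be good, let $u$ be tempered, and put $f=Q(E)u$. If $f=0$, then $u=0$. If $\|\eta_nf\|_{\W^*}$ decays exponentially in $|n|$, then $u$ is exponentially localized.
\end{lemma}

\begin{proof}
Put $\chi_k=\sum_{|n|\le k}\eta_n$. In the finite sum
$$\eta_m\chi_ku=\sum_n\eta_mQ(z)^{-1}\eta_n\,\tilde\eta_nQ(z)\chi_ku$$
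let $z\to E+i0$, and then $k\to\infty$. By \eqref{good}, the terms with $|n|\ge k-1$ tend to zero. Therefore
$$\|\eta_mu\|_\W\le C_\delta\sum_ne^{\delta(|m|+|n|)-\alpha|m-n|}\|\tilde\eta_nf\|_{\W^*}.$$
Both claims follow on taking $\delta$ small.
\end{proof}

For $0<\beta\le1$ put $g(y)=e^{-\beta|y|}$ and $g_n=g(n)$. Deform a configuration $\xi$ into $\xi^s$ by
$$\lambda_{n,i}\mapsto\lambda_{n,i}-sg_n\quad\text{(Model I)},\qquad \ell_n\mapsto\ell_ne^{sg_n}\quad\text{(Model II)}.$$
The corresponding form $Q_s(z)$ is entire in $s$. We take $\Xi$ large enough to contain the deformed cells for real $|s|\le1$.

\begin{lemma}\label{av}
Let $I$ be a compact interval, which in Model II contains no threshold. There are $\beta,s_0>0$ with the following property. For every $\xi$ and every Lebesgue null Borel set $Z\subset I$, the spectral projection of $H(\xi^s)$ for $Z$ vanishes for almost every $s\in(-s_0,s_0)$.
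\end{lemma}

\begin{proof}
Put $\nn u=\|g^{1/2}u\|_\W$ and $\nn F_*=\|g^{1/2}F\|_{\W^*}$. Let $Q_n$ be the part of $Q_s(E)$ on $(n,n+1)$. Put
$$Y_n[u]=\int_n^{n+1}\langle v(y-n)u,u\rangle\,dy\quad\text{or}\quad Y_n[u]=2\int_n^{n+1}\ell^{-1}\|\D u\|^2dy$$
in Models I and II respectively. We first show that for small $\beta$, real $|s|\le1$, $E\in I$ and $F=Q_s(E)u$,
\begin{equation}\label{mon}
-\partial_sQ_s(E)[u]\ge c\,\nn u^2-C\nn F_*^2 .
\end{equation}

Let $\|F\|_n$ be the norm of $F$ as a functional on $H^1_0(\omega\times(n,n+1))$. For every $\delta>0$,
\begin{equation}\label{obs}
\int_n^{n+1}\|u\|^2dy\le\delta\|u\|^2_{\W_{(n,n+1)}}+C_\delta\big(Y_n[u]+\|F\|_n^2\big).
\end{equation}
Otherwise, compactness of $\Xi\times I$ and Rellich's theorem would yield a nonzero solution in one cell with $Y_n[u]=0$. In Model I such a solution vanishes on an open set, hence identically by unique continuation \cite{JK}. In Model II it has $\D u=0$. The equation then reads $(L-E)u(y)=0$, and again $u=0$.

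Since $|g'|\le\beta g$, and $|g-g_n|\le C\beta g$ on $(n,n+1)$, we have
\begin{equation}\label{cacc}
\Big|\sum_ng_nQ_n[u]\Big|\le|Q_s(E)[u,gu]|+C\beta\nn u^2\le\nn F_*\nn u+C\beta\nn u^2 .
\end{equation}
For small $\beta$, \eqref{gard} and \eqref{cacc} give $\nn u^2\le C\int g\|u\|^2dy+C\nn F_*^2$. Test functions supported in different cells are orthogonal, so $\sum g_n\|F\|_n^2\le C\nn F_*^2$. Summing \eqref{obs} with the weights $g_n$ and a small $\delta$, we get
$$\nn u^2\le C\sum_ng_nY_n[u]+C\nn F_*^2,$$
with $C$ independent of $\beta$. Now $-\partial_sQ_s(E)$ equals $\sum g_nY_n$ in Model I, and $\sum g_n(Y_n-Q_n)$ in Model II. With \eqref{cacc}, this proves \eqref{mon} for small $\beta$. We fix such a $\beta$.

Next let $z=E+i\epsilon$, $|s|\le s_0$ and $0\le\sigma\le s_0$, where $\epsilon>0$ and $s_0$ are small. Put $f=Q_{s+i\sigma}(z)u$. Then $\nn F_*\le\nn f_*+C(\sigma+\epsilon)\nn u$. By Taylor's formula,
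$$\im Q_{s+i\sigma}(z)[u]\le\sigma\,\partial_sQ_s(E)[u]+C\sigma^2\nn u^2-c\epsilon\|u\|^2_{L^2}.$$
Hence \eqref{mon} implies
\begin{equation}\label{cx}
\sigma\nn u^2+\epsilon\|u\|^2_{L^2}\le C|\langle f,u\rangle|+C\sigma\nn f_*^2 .
\end{equation}
Inequality \eqref{gard} persists for small $\sigma$. Together with \eqref{cx} it gives $\|u\|_\W\le C\epsilon^{-1}\|f\|_{\W^*}$. By continuity from $\sigma=0$, the operator $Q_{s+i\sigma}(z)$ is invertible.

Fix $f\in L^2$ with compact support, and put $\Phi(\zeta)=\langle Q_\zeta(z)^{-1}f,f\rangle$. This function is holomorphic, and \eqref{cx} gives $|\Phi(s+i\sigma)|\le C_f/\sigma$. Replace the segment $[-s_0,s_0]$ by the two segments joining its ends to $is_0$. On these $|s_0^2-\zeta^2|\le C\im\zeta$, so
$$\Big|\int_{-s_0}^{s_0}(s_0^2-s^2)\,\Phi(s)\,ds\Big|\le C_f$$
uniformly in $E\in I$ and $\epsilon$. For real $s$, $\Phi(s)$ is the Borel transform at $z$ of the spectral measure $\mu_s$ of $H(\xi^s)$ and the vector $\ell^{-1}f$. Thus the measure $\int(s_0^2-s^2)\mu_s\,ds$ is absolutely continuous on $I$, and $\mu_s(Z)=0$ for almost every $s$. It remains to let $f$ run over a countable dense set.
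\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first use a mirror to make the Green function small across a rare word. Then we show that this suffices for exponential decay, and finally we apply Lemma \ref{av}.

The norms in Lemma \ref{bv} are Borel functions of $(\xi,E)$. By that lemma, Fubini's theorem and Fatou's lemma, almost every $E$ has the following properties.

\smallskip
(a) The limits in Lemma \ref{bv}(i) exist almost surely, and their norms have finite moments of order $1/2$. They also exist almost surely if all the cells on one side of a given integer are replaced by $\xi^\circ$.

(b) Put $\mathsf m_n=\EE\|T(n,0)\|^{1/2}+\EE\|T(-n,0)\|^{1/2}$. There are a constant $C_0$ and an infinite set $\mathcal N\subset\mathbb N$ such that
$$\mathsf m_n+\frac1n\sum_{k=0}^n\mathsf m_k\le C_0,\qquad n\in\mathcal N .$$

(c) $E$ is not a threshold. If $E>E_1$, then Theorem \ref{mirror} holds at $E$ with a test cell from the support. Moreover, $2\pi$ and the numbers $\ell_\circ\sqrt{E-E_j}$, $E_j<E$, are rationally independent.

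\smallskip\noindent
For the last property, note that a nontrivial relation cannot hold identically in $E$, because its derivative blows up at the largest threshold involved. By analyticity it holds for at most countably many $E$.

In the next two steps we fix such an $E$, and all operators are taken at $E+i0$. Relations \eqref{coc} and \eqref{fact} remain valid in this limit.

\subsubsection{Projection on the open channels}

We claim that for every $\eps>0$ there are $K\in\mathbb N$ and a set $B$ of words of $K$ cells, of positive probability, such that
\begin{equation}\label{bar}
\PP\big(\|G(K,0)\|\ge\eps\ \big|\ (\xi_0,\dots,\xi_{K-1})\in B\big)\le\eps .
\end{equation}

The pair $(M^-,M^+)=(M_0^-,M_K^+)$ is independent of the word in $(0,K)$, and its law does not depend on $K$. By (a) and \eqref{coc}, the operators $M^\pm+M$ are almost surely invertible. Put
$$\rho^\pm=\Lambda^{-1}(M^\pm+M)^{-1}(M-M^\pm)\Lambda,\qquad \mathsf B=\Lambda^{-1}(M^-+M)^{-1}.$$
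The restriction of $u=Q^{-1}\gamma_0^*f$ to $(0,K)$ is a solution with $M^-\gamma_0u-\nu_0=f$ and $M^+\gamma_Ku+\nu_K=0$. In terms of amplitudes,
\begin{equation}\label{bc}
a_0=\rho^-b_0+\mathsf Bf,\qquad b_K=\rho^+a_K,\qquad G(K,0)f=\Lambda(1+\rho^+)a_K .
\end{equation}
By \eqref{flux} and $\im M^\pm\le0$, the matrices $R^\pm=P\rho^\pm P$ are contractions.

Consider a word made of $k$ copies of the test cell, separated and flanked by $k+1$ \emph{buffers}. The $i$th buffer consists of $n_i$ copies of $\xi^\circ$. Let $\mathbf x\in\h^{2k+2}$ list the amplitudes entering the buffers. Then
\begin{equation}\label{sys}
\mathbf x=\mathbb S\,\mathbb U\,\mathbf x+(\mathsf Bf,0,\dots,0),\qquad \mathbb S=\rho^-\oplus\mathsf S\oplus\dots\oplus\mathsf S\oplus\rho^+ .
\end{equation}
Here $\mathbb U$ is the direct sum of the scattering operators of the buffers, and $a_K$ is the last component of $\mathbb U\mathbf x$. Strictly speaking, we derive \eqref{bc} and \eqref{sys} at non-real $z$. The coefficients converge in norm as $z\to E+i0$. So these equations compute $G(K,0)$ whenever $1-\mathbb S\mathbb U$ is invertible in the limit.

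By (c) and Kronecker's theorem, for arbitrary phases $U_0,\dots,U_k$ we can let $n_i\to\infty$ so that $e^{in_i\ell_\circ p}\to U_iP$ in norm. In the limit $\mathbb U$ annihilates the non-open components, so \eqref{sys} is invertible if and only if its compression to the open vectors is. That compression describes the chain $S_{U_0}*S*\dots*S*S_{U_k}$ between the reflectors $R^-$ and $R^+$. If $N=0$, we take $k=0$; the limiting system is then trivial and gives $G(K,0)=0$.

Let $N\ge1$, and let $\delta>0$ be small. By Theorem \ref{mirror} we can choose the chain so that its matrix $S_*$ has $\|t_*\|=\|t_*'\|\le\delta$. Multiply $U_0$ and $U_k$ by unimodular numbers $\zeta_-$ and $\zeta_+$. The open components then satisfy
\begin{align*}
(1-\zeta_-^2R^-r_*)\,a_0&=\zeta_-\zeta_+R^-t_*'R^+a_K+P\mathsf Bf,\\
(1-\zeta_+^2r_*'R^+)\,a_K&=\zeta_-\zeta_+t_*a_0 .
\end{align*}
Suppose that both matrices on the left have inverses of norm at most $\delta^{-1/3}$. Then the system is uniquely solvable, and $\|a_K\|\le2\delta^{1/3}\|\mathsf Bf\|$.

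For a contraction $Y$ in $\C^N$ with eigenvalues $\mu_i$, and $|\zeta|=1$,
$$\|(1-\zeta Y)^{-1}\|\le2^{N-1}\prod_i|1-\zeta\mu_i|^{-1}.$$
So this norm exceeds $\delta^{-1/3}$ only on a set of $\zeta$ of measure $O(\delta^{1/(3N)})$, uniformly in $Y$. By Fubini's theorem there are non-random $\zeta_\pm$ for which our supposition fails with probability $O(\delta^{1/(3N)})$. The variable $\|\Lambda(1+\rho^+)\|\,\|\mathsf B\|$ is finite, and its law is fixed. Hence, for small $\delta$, the limiting system is invertible and gives $\|G(K,0)\|<\eps$ with probability greater than $1-\eps$.

For fixed $M^\pm$ this is an open condition on the coefficients of \eqref{sys}. By Fatou's lemma it still holds with probability greater than $1-\eps$ for suitable finite $n_i$. For the same reason it holds with such probability for each word in a small neighbourhood $B$ of the word so obtained. All the cells of that word lie in the support, so $B$ has positive probability. This proves \eqref{bar}.

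\subsubsection{Exponential decay of the Green function}

Fix $\eps>0$, and take $K$ and $B$ as in \eqref{bar}. Let $B_m$ be the event $(\xi_m,\dots,\xi_{m+K-1})\in B$, and put $\varpi=\PP(B_m)>0$. Let $\mathcal E_n$ be the event $\|G(n,0)\|>\eps^{1/3}$.

Apply \eqref{fact} with $m'=m+K\le n$. Its two outer factors are independent of $B_m$. By \eqref{bar} and Chebyshev's inequality,
$$\PP(\mathcal E_n\mid B_m)\le\eps+\eps^{1/6}(\mathsf m_m+\mathsf m_{n-m-K}).$$
Summing over $m$ and using (b), we get for $n\in\mathcal N$
$$\EE\Big[1_{\mathcal E_n}\,\frac1{\varpi n}\sum_{m=0}^{n-K}1_{B_m}\Big]\le\eps+2C_0\,\eps^{1/6}.$$
By the ergodic theorem, the factor multiplying $1_{\mathcal E_n}$ tends to $1$ in $L^1$. Thus $\limsup_{n\in\mathcal N}\PP(\mathcal E_n)\le\eps+2C_0\eps^{1/6}$. The probability $\varpi$, however small, has dropped out. Since $\eps$ is arbitrary, $\|G(n,0)\|\to0$ in probability along $\mathcal N$.

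By \eqref{coc}, $T(n,0)=G(n,0)(M_0^-+M_0^+)$. So $\|T(n,0)\|\to0$ in probability along $\mathcal N$ as well. The moments of order $1/2$ are bounded by (b), hence those of order $1/4$ tend to zero. Fix $n_0$ with $\EE\|T(n_0,0)\|^{1/4}\le\frac14$, and put
$$X_k=\log\Big(\tfrac14+\|T((k+1)n_0,kn_0)\|^{1/4}\Big).$$
This sequence is stationary, ergodic and integrable. By Jensen's inequality $\EE X_k\le-\log2$. Now \eqref{coc} and Birkhoff's theorem, applied in both directions, give almost surely
$$\|T(kn_0,in_0)\|\le\exp\Big(4\sum_{i\le l<k}X_l\Big)\le C_\delta\,e^{\delta(|i|+|k|)}\,16^{-(k-i)}$$
for all $i\le k$ and $\delta>0$.

Let $m-n\ge2n_0+2$. Take the least $i$ with $in_0\ge n+1$, and the greatest $k$ with $kn_0\le m-1$. Then
$$\eta_mQ^{-1}\eta_n=(\eta_m\K^+_{kn_0})\;T(kn_0,in_0)\;(\gamma_{in_0}Q^{-1}\eta_n).$$
The norms of the outer factors, and of $\eta_mQ^{-1}\eta_n$ for $|m-n|<2n_0+2$, belong to finitely many stationary sequences. By (a) and the Borel--Cantelli lemma, these grow subexponentially. Since $\|\eta_mQ^{-1}\eta_n\|$ is symmetric in $m$ and $n$, we obtain \eqref{good}. Thus $E$ is almost surely good.

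By Fubini's theorem, for almost every $\xi$ the set $Z(\xi)$ of energies which are not good is Lebesgue null. By Lemmas \ref{bv}(ii) and \ref{dec}, it carries the spectral measure of $H$. This proves part (i).

\subsubsection{Pure point spectrum}

Let $I$, $\beta$ and $s_0$ be as in Lemma \ref{av}. Denote by $\mathcal L$ the set of configurations with no continuous spectrum in $I$ and with all the eigenfunctions for eigenvalues in $I$ exponentially localized. Its complement is a Suslin set, so $\mathcal L$ is measurable.

Take $\xi$ with $Z(\xi)$ null. Let $E\in I\setminus Z(\xi)$, and let $u$ be a tempered solution of $Q_s(E)u=0$. Then $Q_0(E)u=(Q_0(E)-Q_s(E))u$, and the right-hand side decays exponentially. By Lemma \ref{dec}, $u$ is exponentially localized. By Lemma \ref{av}, for almost every $|s|<s_0$ the set $I\cap Z(\xi)$ has spectral measure zero for $H(\xi^s)$. In particular it contains no eigenvalue. Lemma \ref{bv}(ii) now shows that $\xi^s\in\mathcal L$ for these $s$.

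By Fubini's theorem, $\PP(\xi^s\in\mathcal L)=1$ for almost every $|s|<s_0$. The deformation shifts each $\lambda_{n,i}$, respectively $\log\ell_n$, by $\mp sg_n$. By Assumption \ref{A2} these variables have densities of bounded variation. So the laws of $\xi^s$ and $\xi$ differ in total variation by at most $C|s|\sum_ng_n$. Letting $s\to0$, we get $\PP(\xi\in\mathcal L)=1$.

Countably many intervals $I$ cover $\R$ in Model I, and cover $\R$ without the thresholds in Model II. It remains to show that in Model II a fixed $E$ is almost surely not an eigenvalue.

Let $\psi$ be the projection of a fixed $f\in L^2$ on $\ker(H-E)$. Freeze all the variables except $\ell_n$. The map $\ell_n\mapsto\psi\in\W$ is measurable. By Lusin's theorem, for almost every $\ell_n$ there are values $\ell_n'\to\ell_n$, $\ell_n'\neq\ell_n$, along which $\psi'\to\psi$ in $\W$. The two eigenvalue equations give $(Q'(E)-Q(E))[\psi',\psi]=0$, where $Q'$ is the form with $\ell_n'$. Dividing by $\ell_n'-\ell_n$, we find $\partial_{\ell_n}Q(E)[\psi]=0$, where only the form is differentiated. This holds almost surely for all $n$, and hence
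$$0=\sum_n\ell_n\,\partial_{\ell_n}Q(E)[\psi]=Q(E)[\psi]-2\int\ell^{-1}\|\D\psi\|^2dy .$$
Thus $\D\psi=0$. Since $\partial_\varphi$ is skew-symmetric, $\|\psi(y)\|$ is constant, and so $\psi=0$. Letting $f$ run over a countable dense set completes the proof of part (ii). \qed

\end{document}
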